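\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{bigthm}{Theorem}
\renewcommand{\thebigthm}{\Alph{bigthm}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{pro}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\V}{\mathbb V}
\newcommand{\E}{\mathcal E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cC}{\mathcal C}
\newcommand{\cG}{\mathcal G}
\newcommand{\cW}{\mathcal W}
\newcommand{\cY}{\mathcal Y}
\newcommand{\bK}{\mathbf K}
\newcommand{\sA}{\mathsf A}
\newcommand{\sB}{\mathsf B}
\newcommand{\sC}{\mathsf C}
\newcommand{\hh}{\mathrm h}
\newcommand{\vv}{\mathrm v}
\newcommand{\sd}{\mathbin{\triangle}}
\newcommand{\step}[1]{\smallskip\noindent\textsc{Step #1.}}

\begin{document}

\title[Ornstein--Zernike theory for interfaces below $T_c$]{Ornstein--Zernike theory for the interfaces of two-dimensional finite range Ising models below $T_c$}
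\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We obtain sharp Ornstein--Zernike asymptotics for the partition function of an interface in two-dimensional Ising ferromagnets with arbitrary periodic finite range couplings, at every $\beta>\beta_c$. The interaction graph need not be planar, so no dual model is available. Films $\Z^2\times\{1,\dots,H\}$ of the three-dimensional model are included. We also show that the Wulff shape has an analytic boundary of positive curvature, and that the interface converges to a Brownian bridge whose variance is the inverse stiffness. The necessary coarse graining and mixing estimates are proved here, so the results are unconditional.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The line separating two coexisting phases of a two-dimensional system should behave like a directed random walk at all temperatures below the critical one. This belief has three precise forms. The partition function of the interface should obey the Ornstein--Zernike (OZ) formula, the equilibrium crystal should be analytic and strictly convex, and the rescaled interface should be a Brownian bridge.

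Outside the range of low temperature expansions, these statements have been known only for planar models. There, duality turns the interface into a high temperature two-point function, to which the theory of Campanino, Ioffe and Velenik \cite{CIV1,CIV2} applies. An arbitrarily weak coupling between next-nearest neighbours destroys this argument.

We prove all three statements for every periodic finite range Ising ferromagnet in two dimensions, in the whole coexistence region.

\subsection{The model}

Let $\V\subset\R^2$ be a finite union of translates of $\Z^2$. Let $J_{ab}=J_{ba}\ge0$, $a,b\in\V$, be $\Z^2$-invariant couplings of finite range. The pairs with $J_{ab}>0$ form the edge set $\E$, and we assume that $(\V,\E)$ is connected. This covers all connected finite range ferromagnets on $\Z^2$. After shifting the layers slightly and projecting them on the plane, it also covers all such models on $\Z^2\times\{1,\dots,H\}$.

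Edges are drawn as segments, and they may cross. We choose the origin so that no point of $\Z^2$ lies on an edge. Points of $\Z^2$ are called \emph{sites}, and points of $\V$ are called \emph{vertices}. Put $\sigma_e=\sigma_a\sigma_b$ for $e=ab$. For finite $\Lambda\subset\V$, let $Z^+_\Lambda$ be the partition function with weights $\exp(\beta\sum_eJ_e\sigma_e)$ and plus boundary condition. The infinite volume plus state is $\mu^+$, or $\langle\cdot\rangle^+$, and $\beta_c$ is the threshold above which its magnetization is positive.

For $x\in\Z^2\setminus\{0\}$, let $(a_\parallel,a_\perp)$ be orthonormal coordinates along and across $x$. Put $\eta_a=1$ if $a_\perp\ge0$, and $\eta_a=-1$ otherwise. The edges with $\eta_e=-1$ that meet the segment $[0,x]$ form the \emph{seam} $F_x$. Impose the boundary condition $\eta$, and reverse the sign of $J$ on the edges with $\eta_e=-1$ that do not belong to the seam. The two phases then meet at no cost along the two half-lines prolonging $[0,x]$, and an interface is forced between $0$ and $x$. Call $Z^x_\Lambda$ and $\mu^x_\Lambda$ the partition function and the measure.

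The substitution $\sigma\mapsto\sigma\eta$ produces the plus boundary condition, with $J$ reversed on $F_x$ only. Hence $\mu^x=\lim_\Lambda\mu^x_\Lambda$ exists, and so does
\begin{equation}\label{gdef}
g(x)=\lim_{\Lambda\uparrow\V}\frac{Z^x_\Lambda}{Z^+_\Lambda}
=\Bigl\langle\exp\Bigl(-2\beta\sum_{e\in F_x}J_e\sigma_e\Bigr)\Bigr\rangle^+ .
\end{equation}
This is the correlation of two disorder operators \cite{KC}; see \cite{ADTW} for their use in non-planar models. On a planar graph it equals the two-point function of the dual model. The surface tension of an interface parallel to $x$ is
\[
\tau(x)=-\lim_{k\to\infty}\frac1k\log g(kx).
\]
For $\beta>\beta_c$ it extends to a norm on $\R^2$, and it agrees with the usual surface tension defined by Dobrushin boundary conditions (Lemma~\ref{tension}). It is the support function of
\[
\bK=\{t\in\R^2:\ t\cdot x\le\tau(x)\text{ for all }x\},
\]
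which is the Wulff shape rotated by a right angle.

\subsection{The results}

\begin{bigthm}\label{A}
Let $\beta>\beta_c$. There is a positive analytic function $\Psi$ on the unit circle such that, uniformly as $|x|\to\infty$,
\[
g(x)=\frac{\Psi(x/|x|)}{\sqrt{|x|}}\,e^{-\tau(x)}\,(1+o(1)).
\]
\end{bigthm}

\begin{bigthm}\label{B}
Let $\beta>\beta_c$. Then $\partial\bK$ is an analytic curve with everywhere positive curvature. Equivalently, $\tau(\theta)=\tau(\cos\theta,\sin\theta)$ is analytic and the stiffness $\tau(\theta)+\tau''(\theta)$ is positive.
\end{bigthm}

In particular the sharp triangle inequality
\[
\tau(x)+\tau(y)-\tau(x+y)\ge c\,(|x|+|y|-|x+y|)
\]
holds, with $c$ the minimal stiffness. Let $\chi(x)$ be the inverse of the stiffness in the direction of $x$.

\begin{bigthm}\label{C}
Let $\beta>\beta_c$. One can construct, on one probability space, configurations $\sigma$ and $\sigma^+$ with laws $\mu^x$ and $\mu^+$ and a function $h_x:[0,|x|]\to\R$, such that as $|x|\to\infty$:
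\begin{enumerate}
\item with probability tending to one, $\sigma_a=\pm\sigma^+_a$ at all vertices with $0\le a_\parallel\le|x|$ and $\log^3|x|\le\pm(a_\perp-h_x(a_\parallel))\le|x|$;
\item the process $s\mapsto h_x(s|x|)/\sqrt{\chi(x)|x|}$ converges in law, in the uniform topology, to the standard Brownian bridge on $[0,1]$.
\end{enumerate}
\end{bigthm}

At very low temperatures, results of this type go back to Gallavotti \cite{Ga}; see also \cite{Hi,BLP,DKS,HK}. For the nearest neighbour model and all $\beta>\beta_c$, Theorems~\ref{A} and~\ref{B} follow from the exact solution, or by duality from \cite{CIV1}. The invariance principle in that case is due to Greenberg and Ioffe \cite{GI}, and it was extended to planar Potts models in \cite{CIV2}. An OZ theory of interfaces without duality was proposed in \cite{CIV1}, in the perturbative Pirogov--Sinai setting. We know of no earlier result of this kind for a non-planar model up to $T_c$. A related problem without duality, that of finite connections in supercritical Bernoulli percolation in dimensions $d\ge3$, is treated in \cite{AK,FH}.

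Our interface is pinned at two points of the infinite system. We do not study its interaction with the walls of a box.

\subsection{Probabilistic picture behind the proof}

In the random-cluster representation, $g(x)$ is the probability that no open cycle separates $0$ from $x$. This event does not produce a dual path. It forces only a connected chain of boxes in which the infinite cluster misbehaves. We call this chain the contour. Its size is at most a large multiple of $|x|$, but it has no evident renewal structure and satisfies no BK inequality.

The main step is to show that the contour consists mostly of a single strand. A typical transversal line meets it in a bounded number of places. So, on a well chosen scale $K$, the strands are either much closer than $K$ or much farther apart. In most strips of width $K$, one tight group of strands carries the change of phase and costs at least the full surface tension. Any distant strand costs extra. A local surgery then creates standard necks, at which contours can be cut and glued freely. Exponential mixing turns the resulting chain of pieces into a random walk.

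\subsection{Organization of the paper}

Section~\ref{ren} constructs the contours and proves the separation of masses. Section~\ref{oz} reduces the problem to a random walk and proves the three theorems. Both sections use two a priori estimates, Propositions~\ref{unique} and~\ref{mixing}. They are proved in Sections~\ref{secunique} and~\ref{secmixing}, which rely only on Subsection~\ref{rep}.

\section{Renormalization}\label{ren}

From now on $\beta>\beta_c$ is fixed. Constants $c,C\in(0,\infty)$ may change from line to line. We write $B(z,r)$ for the closed disc and $B_r=B(0,r)$.

\subsection{The random-cluster representation}\label{rep}

Fix a finite connected subgraph $G_0$ whose $\Z^2$-translates cover $\E$ and which meets its four neighbouring translates. For $Q\subset\Z^2$, let $\E_Q$ be the set of edges of $\bigcup_{z\in Q}(z+G_0)$. It is connected whenever $Q$ is connected by nearest neighbour steps.

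A \emph{cycle} is a finite set of edges with all degrees even. Its winding number mod $2$ around a site $z$ is denoted $w(\lambda,z)$. Fix $R\ge10$ so large that $G_0\subset B_{R/2}$ and the following hold. Cycles of diameter at most $R$ are called \emph{short}.
\begin{itemize}
\item[(G1)] Any two vertices $a,b$ are joined by a path in the $R$-neighbourhood of $[a,b]$.
\item[(G2)] There are short cycles $\lambda_z\subset B(z,R)$, $z\in\Z^2$, such that every cycle $\lambda$ is the sum mod $2$ of the $\lambda_z$ with $w(\lambda,z)=1$ and of short cycles lying in the $R$-neighbourhood of $\lambda$.
\end{itemize}
To obtain (G2), map the square lattice periodically into the graph, sending bonds to paths, and let $\lambda_z$ be the images of the plaquettes. Adding one short cycle per edge turns $\lambda$ into the image of a nearby lattice cycle, which is the sum of the plaquettes around which it winds.

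For $S\subset\V$, let $\partial S$ be the set of edges with exactly one end in $S$. A \emph{cut} between sites $u$ and $v$ is a finite set $F\subset\E$ such that
\[
|F\cap\lambda|\equiv w(\lambda,u)+w(\lambda,v)\pmod2\qquad\text{for all cycles }\lambda .
\]
By (G2), it is enough to test short cycles. The edges crossed an odd number of times by a generic polygonal line from $u$ to $v$ form a cut. The seam $F_x$ is a cut between $0$ and $x$. Two cuts between the same sites differ by $\partial S$ for a finite $S$.

Let $U$ be a convex set at distance more than $R$ from $u$ and $v$. A cut $F$ has a \emph{potential} $s:\V\cap U\to\{\pm1\}$, defined up to sign by $s(a)s(b)=(-1)^{|F\cap\pi|}$ for any path $\pi$ from $a$ to $b$ in the $R$-neighbourhood of $U$. If $U$ is a wide strip separating $u$ from $v$, then $s$ takes opposite values at the two ends of $U$. This is seen by following a large cycle which runs along $U$ and surrounds $u$.

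Let $\phi^\xi_U$ be the random-cluster measure with $q=2$, $p_e=1-e^{-2\beta J_e}$ and boundary condition $\xi$, on the edges contained in $U$. The superscripts $0$ and $1$ mean free and wired. For $\Lambda\subset\V$, the measure $\phi^1_\Lambda$ lives on the edges touching $\Lambda$. The infinite volume wired measure is $\phi$. We use the following standard tools \cite{Gr}: the FKG inequality, comparison of boundary conditions, the domain Markov property, finite energy, the Edwards--Sokal coupling, and the monotone coupling obtained by revealing edges one at a time.

Let $D(u,v)$ be the decreasing event that there is a cut between $u$ and $v$ made of closed edges. The Edwards--Sokal expansion gives
\[
Z^x_\Lambda/Z^+_\Lambda=\phi^1_\Lambda(D_\Lambda),\qquad
D_\Lambda=\{F_x\sd\partial S\text{ is closed for some }S\subset\Lambda\}.
\]
The events $D_\Lambda$ increase to $D(0,x)$ and the measures decrease to $\phi$. Hence
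\begin{equation}\label{gFK}
g(x)=\phi(D(0,x)).
\end{equation}
Cuts can be added mod $2$, so FKG gives $g(x+y)\ge g(x)g(y)$. Therefore $\tau$ exists, it extends to a seminorm, and
\begin{equation}\label{apriori}
g(x)\le e^{-\tau(x)} .
\end{equation}

\begin{lem}\label{tension}
Let $\Lambda_N$ be the set of vertices in the square having $0$ and $Nx$ as midpoints of two opposite sides. Let $Z^\eta_{\Lambda_N}$ be the partition function with the original couplings and boundary condition $\eta$. Then
\[
\tau(x)=-\lim_{N\to\infty}\frac1N\log\frac{Z^\eta_{\Lambda_N}}{Z^+_{\Lambda_N}},\qquad\text{and}\qquad\tau(x)\ge c|x| .
\]
\end{lem}

\begin{proof}
The ratio is the $\phi^1_{\Lambda_N}$-probability that $F\sd\partial S$ is closed for some $S\subset\Lambda_N$, where $F$ differs from $F_{Nx}$ by boundedly many edges. By monotonicity and finite energy it is at most $Cg(Nx)$. Conversely, fix $\Lambda$. The event occurs if the translates of $D_\Lambda$ by $jx$, $j_0\le j\le N-j_0$, occur and boundedly many further edges are closed. By FKG the ratio is at least $c(\Lambda,x)\,\phi^1_\Lambda(D_\Lambda)^N$. Let $N\to\infty$, then $\Lambda\uparrow\V$, and finally replace $x$ by large multiples of $x$. This gives the first claim.

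For the second we follow Lebowitz and Pfister \cite{LP}. Put $m_a=\langle\sigma_a\rangle^+_{\Lambda_N}$ and $f_a=\langle\sigma_a\rangle^\eta_{\Lambda_N}/m_a$. Lebowitz's inequality \cite{Le} states that
\[
\langle\sigma_a\sigma_b\rangle^+_{\Lambda_N}-\langle\sigma_a\sigma_b\rangle^\eta_{\Lambda_N}\ge m_am_b|f_a-f_b| .
\]
By (G1) there are $cN|x|$ edge-disjoint paths from the boundary vertices with $f=1$ to those with $f=-1$. So the $\beta$-derivative of $\log(Z^+_{\Lambda_N}/Z^\eta_{\Lambda_N})\ge0$ is at least $cN|x|$ on $[(\beta+\beta_c)/2,\beta]$. Integrate.
\end{proof}

A vertex is \emph{$k$-long} if it is connected to a vertex at distance at least $k$. Let $\cG(z,r,k)$ be the event that every disc of radius $k$ contained in $B(z,r)$ contains a $k$-long vertex, and that all $k$-long vertices of $B(z,r)$ are connected inside $B(z,r+k)$.

\begin{pro}\label{unique}
For large $k$, all $r\ge k$, all sites $z$, vertices $a$ and boundary conditions $\xi$,
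\[
\phi^\xi_{B(z,r+5k)}(\cG(z,r,k))\ge1-r^2e^{-c\sqrt k},\qquad
\phi^\xi_{B(a,2k)}(a\text{ is $k$-long})\ge c .
\]
\end{pro}

\begin{pro}\label{mixing}
For every edge $e=ab$ and $n\ge R$,
\[
\phi^1_{B(a,n)}(e\text{ open})-\phi^0_{B(a,n)}(e\text{ open})\le Ce^{-cn}.
\]
\end{pro}

Both propositions will be proved uniformly over all couplings $J'\ge J$ on $\E$, periodic or not. Letting some couplings tend to infinity, we see that \emph{they remain true, with the same constants, when any set of edges is conditioned to be open}.

\subsection{Contours}

Let $\ell\ge100R$ be a large integer and $L=100\ell$. We distinguish three kinds of sites.
\begin{itemize}
\item A site $z$ is \emph{good} if the configuration in $B(z,10\ell)$ has a cluster $\Xi(z)$ which has a vertex in every disc of radius $\ell$ contained in $B(z,9\ell)$, and which contains all $\ell$-long vertices of $B(z,4\ell)$.
\item It is \emph{void} if all edges meeting $B(z,\ell)$ are closed. A void site is not good.
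\item It is \emph{bad} if it is not good, or if it lies within distance $50\ell$ of a void site.
\end{itemize}
Whether $z$ is bad is decided inside $B(z,52\ell)$. If $z,z'$ are good and $|z-z'|\le3\ell$, then $\Xi(z)$ and $\Xi(z')$ share a vertex in $B(z,\ell)$.

\begin{lem}\label{robust}
Opening all edges of $\E_Q$, where $Q$ is a lattice square of side at least $L$, creates no bad site.
\end{lem}

\begin{proof}
It creates no void site. Let $z$ be good, and let $a\in B(z,4\ell)$ become $\ell$-long. Then $a$ is connected in $B(z,5\ell+R)$ to $z'+G_0$ for some $z'\in Q$. Take a square $Q'\subset Q$ of side $2\ell+4R$ containing $z'$. The open connected graph $\E_{Q'}$ lies in $B(z,9\ell)$ and contains all vertices of a disc of radius $\ell$. So it meets $\Xi(z)$.
\end{proof}

A \emph{bad chain} is a sequence of bad sites with steps of length at most $10L$. Given sites $u,v$, add them to the set of bad sites. Let $\cC$ be the component of $u$ when steps of length at most $L$ are allowed. Let $\cC^*\supset\cC$ be the component of $u$ when steps of length at most $10L$ are allowed.

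By Proposition~\ref{unique}, an $L\times L$ square contains a bad site with probability $o(1)$ as $\ell\to\infty$, whatever the configuration at distance $L$ from it. We fix $\ell$ so large that the Peierls argument gives, for $p\in\R^2$ and $r\ge100L$,
\begin{gather}
\phi^\xi_{B(p,r)}\bigl(\text{a bad chain starts in $B(p,L)$ and leaves }B(p,r/10)\bigr)\le Ce^{-cr},\label{chain}\\
\phi(|\cC^*|\ge m)\le Ce^{-cm}.\label{size}
\end{gather}
The estimate \eqref{chain} also holds when some edges are conditioned to be open.

\begin{lem}\label{local}
On $D(u,v)$ we have $v\in\cC$, and there is a closed cut between $u$ and $v$ all of whose edges are within distance $15\ell$ of $\cC$.
\end{lem}

\begin{proof}
Let $F$ be a closed cut. For each good site $z$ at distance more than $11\ell$ from $u$ and $v$, let $s_z$ be the potential of $F$ in $B(z,10\ell)$ which equals $1$ on $\Xi(z)$. For two such sites with $|z-z'|\le3\ell$ we have $s_z=s_{z'}$ on $B(z,5\ell)$.

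For each cluster without $\ell$-long vertices, choose a site $z$ within distance $1$ of one of its vertices. Put the cluster in $S$ if $s_z$ is defined and equals $-1$ on it. The set $S$ is finite, and $F'=F\sd\partial S$ is a closed cut.

Let $e$ be at distance more than $15\ell$ from $u$, $v$ and all bad sites. Let $z$ be a site within distance $1$ of $e$. An endpoint $a$ of $e$ either belongs to $\Xi(z)$ or lies in a cluster without $\ell$-long vertices. In both cases $a\in S$ if and only if $s_z(a)=-1$. Hence $e\notin F'$.

Let $F''$ be the part of $F'$ within distance $15\ell$ of $\cC$. It is far from the rest of $F'$, so for short cycles
\[
|F''\cap\lambda|\equiv w(\lambda,u)+\mathbf 1_{v\in\cC}\,w(\lambda,v).
\]
By (G2) this holds for all cycles. A very large cycle around $u$ and $v$ shows that $v\in\cC$.
\end{proof}

On $D(u,v)$, the \emph{contour} $\Gamma$ consists of $\cC$ and the states of the edges within distance $3L$ of $\cC$. We call these edges \emph{frozen}. They determine $\cC$, and by Lemma~\ref{local} they witness $D(u,v)$. Identifying $\Gamma$ with a cylinder event, we get
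\begin{equation}\label{sumcontours}
g(x)=\sum_{\Gamma:\,0\to x}\phi(\Gamma).
\end{equation}

The next lemma will extract short interfaces from a long one.

\begin{lem}\label{split}
Let $F$ be a finite set of edges and let $a,b$ be sites with $|a-b|>2r+6R$. Suppose that every short cycle meeting $F$ oddly lies in $B(a,r)\cup B(b,r)$. Suppose also that some cycle avoiding $B(a,r+2R)\cup B(b,r+2R)$ meets $F$ oddly. Then both $B(a,r)$ and $B(b,r)$ contain short cycles meeting $F$ oddly. Moreover, some cut between $a$ and $b$ coincides with $F$ on the edges avoiding the two larger discs.
\end{lem}

\begin{proof}
By (G2), a cycle avoiding the larger discs satisfies
\[
|F\cap\lambda|\equiv\alpha\,w(\lambda,a)+\alpha'\,w(\lambda,b),
\]
where $\alpha$ and $\alpha'$ count the $\lambda_z$ in $B(a,r)$ and in $B(b,r)$ that meet $F$ oddly. A very large cycle gives $\alpha\equiv\alpha'$, so both are odd. Let $F_1$ be any cut between $a$ and $b$. In the graph formed by the edges avoiding the larger discs, $F\sd F_1$ meets all cycles evenly, so it agrees there with some $\partial S$. Take $F_1\sd\partial S$.
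\end{proof}

\subsection{Walls}

Let $\gamma$ be a piecewise smooth curve and let $r:\gamma\to[100L,\infty)$ be $1$-Lipschitz. The \emph{wall} of $\gamma$ is the set $W$ of edges meeting $\bigcup_{p\in\gamma}B(p,r(p))$. We say that $\gamma$ is \emph{sealed} if for no $p\in\gamma$ does a bad chain start in $B(p,L)$ and leave $B(p,r(p)/10)$. This depends only on the restriction $\omega_W$ of the configuration to $W$.

\begin{lem}\label{sealed}
If $\gamma$ is sealed, then a single cluster of $\omega_W$ contains all open paths in $W$ that start with an edge meeting $\gamma$ at some point $p$ and leave $B(p,r(p)/2)$. This cluster meets all the discs $B(p,r(p)/2)$.
\end{lem}

\begin{proof}
Consider the components of $\bigcup_{z\text{ bad}}B(z,2)$ that meet $\gamma$. Fill their holes and keep the maximal ones. If $p\in\gamma$ lies in such a set, the set is contained in $B(p,r(p)/3)$. Remove these sets from $\gamma$ and add their boundaries.

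The result $\tilde\gamma$ is connected, and each of its points is within distance $1$ of a good site. The corresponding sets $\Xi(z)$ therefore belong to one cluster of $\omega_W$. A path as in the statement meets $\tilde\gamma$. Its vertex next to the meeting point is $\ell$-long, so it belongs to one of these $\Xi(z)$.
\end{proof}

Let $\gamma$ be a Jordan curve and let $W$ be a finite set containing all edges that meet $\gamma$. A configuration on $W$ \emph{screens} if at most one of its clusters is incident to edges of $\E\setminus W$ on both sides of $\gamma$. Given such a configuration, the total number of clusters is a function of the inner edges plus a function of the outer edges. The two sides are therefore independent. By Lemma~\ref{sealed}, the wall of a sealed Jordan curve screens.

The next two lemmas adapt Alexander's passage from weak mixing to ratio weak mixing \cite{Al}.

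\begin{lem}\label{bayes}
Let $\nu$ be $\phi$ conditioned on the states of finitely many edges. Let $A,A'$ be local events off $W$, on opposite sides of $\gamma$. Suppose that $\omega_W$ screens with $\nu$-probability at least $p$. Suppose that its laws under $\nu(\cdot|A)$, $\nu(\cdot|A')$ and $\nu(\cdot|A\cap A')$ are within total variation distance $\delta\le p/100$ of its law under $\nu$. Then
\[
\Bigl|\frac{\nu(A\cap A')}{\nu(A)\nu(A')}-1\Bigr|\le\frac{10\,\delta}{p}.
\]
\end{lem}

\begin{proof}
Let $f_A,f_{A'},f_{A\cap A'}$ be the densities of the three conditional laws of $\omega_W$. At a screening configuration, Bayes' formula shows that the ratio equals $f_Af_{A'}/f_{A\cap A'}$. The sum of the three quantities $|f-1|$ has mean at most $6\delta$. So it is at most $6\delta/p$ at some screening configuration.
\end{proof}

\begin{lem}\label{ratio}
There is $c_1>0$ with the following property. Let $A,A'$ depend on finite sets of edges on opposite sides of $\gamma$. Let $d(z)$ be the distance from $z$ to these edges. If $\sum e^{-c_1d(z)}\le c_1$, where the sum is over the sites within distance $1$ of $\gamma$, then
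\[
\tfrac12\,\phi(A)\phi(A')\le\phi(A\cap A')\le2\,\phi(A)\phi(A').
\]
\end{lem}

\begin{proof}
Use the wall with $r=d/2$. All the measures in Lemma~\ref{bayes} lie between the two obtained by closing, or opening, all edges on which $A$ and $A'$ depend. In a monotone coupling, Proposition~\ref{mixing} gives $\delta\le C\sum d(z)^2e^{-cd(z)}$. By \eqref{chain}, the same bound holds for the probability that $\gamma$ is not sealed.
\end{proof}

\subsection{Cone points}

Fix $t\in\partial\bK$. Constants may now depend on $t$. We call the direction of $t$ \emph{horizontal}, and write $(z_\hh,z_\vv)$ for orthonormal coordinates along and across $t$.

\begin{pro}\label{cones}
There are $\kappa_0\ge1$, $K\ge100L$ and $c>0$ with the following property. Let $t\cdot x\ge\tau(x)/2$ and let $n=x_\hh$ be large. On $D(0,x)$, outside an event of probability at most $e^{-t\cdot x-cn}$, there are at least $cn$ sites $y\in\cC^*$ such that $n/5\le y_\hh\le4n/5$, their horizontal distances are at least $50\kappa_0K$, and
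\begin{equation}\label{conepoint}
|z_\vv-y_\vv|\le\kappa_0\,(K+|z_\hh-y_\hh|)\qquad\text{for all }z\in\cC^*.
\end{equation}
\end{pro}

\begin{proof}
By \eqref{size} there is $A$ such that $|\cC^*|\le An$ outside an event of probability $e^{-t\cdot x-n}$. We assume this bound throughout. Let $c_0>0$ be such that the right side of \eqref{chain}, with $r=K/5$, is at most $e^{-c_0K}$ for large $K$. Fix $\varepsilon\le10^{-3}$ with $9\varepsilon|t|\le c_0/300$.

\step1 \emph{Choice of a scale.}
Put $H=5LA/\varepsilon$. Consider $\lceil H^2/\varepsilon\rceil$ integer scales $K_1<K_2<\cdots$ with $K_{j+1}=K_j^7$, where $K_1$ is large. For an integer $s\in[0,n]$, let $\cC^*_s=\{z\in\cC^*:|z_\hh-s|\le2L\}$. Call the vertical line at $s$ \emph{thin} on scale $K$ if no two sites of $\cC^*_s$ are at a distance in $[K^{1/3},K^2]$.

All but $\varepsilon n$ lines have $|\cC^*_s|\le H$. Each of these fails to be thin on at most $H^2$ scales, because the intervals $[K_j^{1/3},K_j^2]$ are disjoint. So on one of the scales, which we call $K$, all but $3\varepsilon n$ lines are thin. Put $N=n/K$.

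Divide the plane into vertical strips $S_i$ of width $K$ with integer boundaries. The two \emph{inner lines} of a strip are at distance $\lceil\sqrt K\rceil$ from its sides. A strip is \emph{tame} if it lies in $\{K\le z_\hh\le n-K\}$, its inner lines are thin, and it contains at most $HK$ sites of $\cC^*$. By averaging over the $K$ possible divisions, we find one in which at most $8\varepsilon N$ of the strips meeting $\{0\le z_\hh\le n\}$ are not tame.

\step2 \emph{A tame strip contains an interface.}
Let $F$ be the cut of Lemma~\ref{local}. Take the edges of $F$ whose midpoints lie between the inner lines of a tame strip. Divide them into classes, linking two edges if their distance is at most $R$. Each class has diameter at most $H'K$, where $H'\ge1$ does not depend on $K$.

Consider a cycle following a huge rectangle which surrounds $0$ and whose right side is the middle line of the strip. It meets $F$ oddly, and only near that line. So it meets some class $F_1$ oddly.

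A short cycle meets at most one class, and near the strip it meets $F$ evenly. Hence the short cycles meeting $F_1$ oddly are within $2R$ of the inner lines. Each is within distance $L$ of a site of the corresponding $\cC^*_s$, and two of them are at distance much less than $K^2$. Put $r=2K^{1/3}$. By thinness they lie in $B(a,r)\cup B(b,r)$, for sites $a,b\in\cC^*$ within $2L$ of the left and right inner lines. By Lemma~\ref{split} the following event occurs:
\begin{quote}
$I(a,b)$: there is a cut between $a$ and $b$, contained in $B(a,2H'K)$, whose edges avoiding $B(a,2r)\cup B(b,2r)$ are closed and have their midpoints between the inner lines.
\end{quote}
Closing the edges that meet the two small discs produces $D(a,b)$. By \eqref{apriori} and $\tau(b-a)\ge t\cdot(b-a)$,
\begin{equation}\label{stripcost}
\phi(I(a,b))\le C^{r^2}g(b-a)\le\exp\bigl(-|t|K+CK^{2/3}\bigr).
\end{equation}

\step3 \emph{Most strips contain nothing else.}
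Call a tame strip \emph{spoiled} if its middle third contains a site $w\in\cC^*$ with $|w-a|>3H'K$. Call it \emph{clean} otherwise. In a spoiled strip a bad chain starts at $w$ and leaves $B(w,K/50)$. This event is decided in $B(w,K/5)$ and has probability at most $e^{-c_0K}$.

Fix the scale, the division, and the sites $a,b,w$ in all strips. The events just described are supported in convex sets of diameter $O(K)$ at mutual distances at least $\sqrt K$. We remove them one by one with Lemma~\ref{ratio}. The probability of their intersection is at most $4^N$ times the product of their probabilities.

There are at most $3N$ chosen sites, and they lie in $\cC^*$. So they can be ordered along a tour that starts at $0$ and has length at most $20LAn$. The number of choices is therefore at most $\exp(CN\log K)$. By \eqref{stripcost}, the probability that at least $N/100$ strips are spoiled is at most
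\[
\exp\Bigl(-(1-9\varepsilon)|t|n-\frac{c_0n}{100}+CnK^{-1/3}\Bigr)\le e^{-t\cdot x-c_0n/300},
\]
provided $K_1$ is large. The number of scales and divisions is bounded. We may thus assume that at most $N/50$ strips meeting $\{0\le z_\hh\le n\}$ are not clean.

\step4 \emph{Cones.}
For $f\ge0$ on $\Z$, the Hardy--Littlewood maximal inequality says that at most $6\sum f/\lambda$ indices $i$ satisfy $\sum_{|j-i|\le k}f_j>\lambda k$ for some $k\ge1$. Apply it twice. We find at least $N/10$ clean strips $S_i$ in the middle half of $[0,n]$ such that, for all $k\ge1$:
\begin{itemize}
\item at most $k/2$ of the strips $S_j$ with $|j-i|\le k$ that meet $\{0\le z_\hh\le n\}$ are not clean;
\item the strips $S_j$ with $|j-i|\le k$ contain at most $100AkK$ sites of $\cC^*$.
\end{itemize}
In such a strip choose $y\in\cC^*$ within $10L$ of the middle line. Let $z\in\cC^*\cap S_j$ and $k=|j-i|$. If $k\ge N/20$, then $|z-y|\le10LAn\le CkK$.

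Otherwise, on each side of $S_i$ there is a clean strip $S_{j'}$ with $k<|j'-i|\le3k+3$. The slab between their middle lines contains at most $C(k+1)K$ sites of $\cC^*$. Each of them is joined within the slab to the $10L$-neighbourhood of one of the two lines, and some chain in the slab joins the two neighbourhoods. By cleanness, $\cC^*$ meets each neighbourhood in a set of diameter at most $6H'K$. So again $|z-y|\le C(k+1)K$.

This is \eqref{conepoint}. It remains true if $K$ is replaced by the largest scale. Finally, keep a well separated subfamily of the sites $y$.
\end{proof}

\subsection{Space of irreducible contours}

Put $M=10L$, $\kappa=14\kappa_0$, and
\[
\cY=\{z\in\R^2:\ |z_\vv|\le L+\kappa(|z_\hh|-M)_+\}.
\]
We define a standard configuration $\omega^\natural$. Fix an edge $e_*$, the \emph{marker}, within distance $R$ of the point $(-M+5\ell,10\ell)$. The open edges of $\omega^\natural$ are those of $\E_{\{|z_\vv|\ge2\ell\}}$, except for $e_*$. Thus a closed horizontal corridor separates an open upper zone from an open lower zone. The set $\cC^\natural$ of bad sites of $\omega^\natural$ contains the sites with $|z_\vv|\le49\ell$, and is contained in $\{|z_\vv|\le53\ell\}$.

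In the rest of this section an edge is located at its midpoint. A site $y$ with $u_\hh+M<y_\hh<v_\hh-M$ is a \emph{neck} of a contour $\Gamma$ from $u$ to $v$ if:
\begin{itemize}
\item[(N1)] $\cC$ coincides with $y+\cC^\natural$ in the strip $|z_\hh-y_\hh|\le M$;
\item[(N2)] the frozen edges in this strip have the same states as in $y+\omega^\natural$;
\item[(N3)] $\cC\subset y+\cY$.
\end{itemize}

\begin{lem}\label{necks}
\textup{(a)} Distinct necks are at horizontal distance more than $1.9M$.

\textup{(b)} If a neck $y'$ is to the right of a neck $y$, then the right half of $y'+\cY$ lies in $y+\cY$, and the left half of $y+\cY$ lies in $y'+\cY$.

\textup{(c)} Suppose that two contours satisfy \textup{(N1)} and \textup{(N2)} at $y$, and that both start to the left of the strip and end to its right. Then the part of the first to the left of $y$ and the part of the second to the right of $y$ form a contour.
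\end{lem}

\begin{proof}
(a) Suppose $0\le y'_\hh-y_\hh\le1.9M$. The sites next to $y'+(-M+5\ell,0)$ are void and lie in the strip of $y$. Hence $|y'_\vv-y_\vv|\le4\ell$. So the closed frozen edge $y'+e_*$ lies in the upper zone of $y$, inside its strip. It must be $y+e_*$.

(b) Put $d=y'_\hh-y_\hh$. A site within distance $1$ of $y'-(M/2,0)$ belongs to $\cC\subset y+\cY$. Hence $|y'_\vv-y_\vv|\le L+1+\kappa(d-3M/2+1)$. This gives the first inclusion, since $\kappa(M/2-1)\ge L+1$. The second is symmetric.

(c) Badness is decided locally, and the two contours agree for $|z_\hh-y_\hh|\le M-4L$. The set $y+\cC^\natural$ is connected within the strip. So the glued set of sites is the component $\cC$ of the glued configuration.

It remains to glue the cuts given by Lemma~\ref{local}. Near the vertical line through $y$, the potential of such a cut is constant on each of the two open zones, with opposite values. All other vertices near the line are isolated. We may flip the potential at any isolated vertex, and the cut stays closed. We can thus arrange that both cuts agree, for $|z_\hh-y_\hh|\le L/2$, with the edge boundary of the upper zone. The left part of the first and the right part of the second then satisfy the definition of a cut on all short cycles.
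\end{proof}

Cut a contour along the vertical lines through its necks. If there is at least one neck, we obtain a word
\begin{equation}\label{word}
\Gamma=w_0w_1\cdots w_{m+1},\qquad m\ge0 .
\end{equation}
It has an initial letter $w_0$, middle letters $w_1,\dots,w_m$, and a final letter $w_{m+1}$. Letters are regarded modulo translations. By Lemma~\ref{necks}, every such sequence of letters is a contour, and its necks are exactly the junctions. Indeed, by (a) and (b), each of (N1)--(N3) need only be tested up to the nearest junction on either side. The letters of a word are cylinder events on disjoint sets of edges.

\begin{thm}\label{gap}
There is $\nu>0$ such that, for all $x\in\Z^2$,
\[
\phi\bigl(D(0,x),\ \text{the contour has fewer than $\nu|x|$ necks}\bigr)\le Ce^{-t\cdot x-\nu|x|}.
\]
\end{thm}

\subsection{Proof of Theorem~\ref{gap}}

If $t\cdot x<\tau(x)/2$, the bound follows from \eqref{apriori}. Otherwise $|x|\le Cn$. We may then assume the conclusion of Proposition~\ref{cones}, and we select $m=\lceil cn\rceil$ of its sites by a fixed rule.

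\step1 \emph{The surgery.}
For a selected site $y$, put
\[
\rho_y=y+\{|z_\hh|\le K,\ |z_\vv|\le3\kappa_0K\}.
\]
Let $T_y$ be the union of the two vertical sides of $\rho_y$ and the horizontal segment through $y$ that joins them. Let $Q_y$ be the lattice square with centre $y$ and side $20\kappa_0K$. By \eqref{conepoint}, $\cC^*$ stays at distance more than $5L$ from the top and bottom of $\rho_y$, and it does not pass above or below $\rho_y$.

Given a set $I$ of selected sites, define $\omega'$ by doing the following, in order, for each $y\in I$:
\begin{enumerate}
\item open all edges of $\E_{Q_y}$ except those within distance $L$ of $\cC$;
\item put the configuration $y+\omega^\natural$ in $\rho_y$;
\item close all edges within distance $3\ell$ of the vertical sides of $\rho_y$.
\end{enumerate}
Then $\omega'\in D(0,x)$. To see this, take the cut of Lemma~\ref{local}. Its potential is constant near the top of $\rho_y$ and takes the opposite value near the bottom. Inside $\rho_y$, give the first value to the vertices of the upper zone and the second to all other vertices. The resulting cut is closed in $\omega'$. Let $\Gamma'$ and $\cC'$ refer to $\omega'$.

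\step2 \emph{Every site of $\cC'$ belongs to $\cC^*$ or is within $2L$ of $\cC\cup\bigcup_{y\in I}T_y$.}
We argue by induction along a chain from $0$. Let $z$ be the next site, and suppose that it is at distance more than $2L$ from $\cC\cup\bigcup T_y$. In $B(z,52\ell)$ the surgery amounts to opening at most one $\E_{Q_y}$. By Lemma~\ref{robust}, $z$ was already bad in $\omega$. It is not within $3L$ of any $T_y$, since all edges in $B(z,52\ell)$ would then be open. So the preceding site is within $2L$ of $\cC^*$, and $z\in\cC^*$.

\step3 \emph{$\cC'$ contains $\cC\setminus\bigcup_{y\in I}\rho_y$ and all sites within $49\ell$ of $\bigcup_{y\in I}T_y$.}
The sites within distance $1$ of $T_y$ are void, so those within $49\ell$ are bad. Consider a site of $\cC$ outside the rectangles and farther than $49\ell$ from their sides. If it was not good, its disc of radius $10\ell$ is unchanged. If it was within $50\ell$ of a void site, that site is still void. So it remains bad. Finally, a site outside $\rho_y$ which is one step away from a site of $\cC\cap\rho_y$ is within $L$ of a vertical side. So chains in $\cC$ can be rerouted along $T_y$. (This step is the reason for including void sites in the definition of badness.)

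\step4 \emph{The necks of $\Gamma'$.}
Let $y\in I$. By Steps 2 and 3, $\cC'$ agrees with $y+\cC^\natural$ for $|z_\hh-y_\hh|\le K-3L$. Elsewhere, Step 2 and \eqref{conepoint} give
\[
|z_\vv-y_\vv|\le7\kappa_0|z_\hh-y_\hh|\le\kappa(|z_\hh-y_\hh|-M),\qquad z\in\cC'.
\]
So $y$ is a neck of $\Gamma'$.

Conversely, let $y'$ be a neck of $\Gamma'$ at horizontal distance more than $20\kappa_0K$ from $I$. Near its strip the configuration is unchanged and $\cC\subset\cC'$. The part of $\cC'$ in the strip is connected and meets $\cC$. So (N1) and (N2) hold for $\Gamma$. Each $\rho_y$ lies in the convex hull of the sites of $\cC'$ near its corners, and hence in $y'+\cY$. With Step 3 this gives (N3). So $y'$ is a neck of $\Gamma$. By Lemma~\ref{necks}(a), $\Gamma'$ has at most $C|I|$ more necks than $\Gamma$.

\step5 \emph{Counting.}
Let $k=\lceil\delta m\rceil$. Let $E$ be the event that $D(0,x)$ and the conclusion of Proposition~\ref{cones} hold, and that there are fewer than $k$ necks. For a fixed set $I$ of $k$ sites, the surgery acts inside a fixed set of at most $Ck$ edges. Its image has at most $Ck$ necks, and they include $I$. Use finite energy and sum over $I$:
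\[
\binom mk\phi(E)\le C^k\,2^{Ck}\,g(x).
\]
The constants do not depend on $\delta$, and $\binom mk\ge(m/k)^k$. For small $\delta$ we get $\phi(E)\le e^{-k}g(x)\le e^{-k-t\cdot x}$. \qed

\section{Ornstein--Zernike formula}\label{oz}

The letters in \eqref{word} interact. We first show that the interaction decays exponentially in the number of letters in between. This plays the role of \cite[Lemma 3.1]{CIV1}, and the proof uses cone confinement in the spirit of \cite{CIV2,OV}. We then remove the interaction by grouping letters into blocks.

\subsection{Basic decoupling estimate}

\begin{lem}\label{decouple}
There is $\theta<1$ with the following property. Let $\sA,\sB,\sC$ be consecutive subwords of a contour, where $\sB$ consists of $k\ge0$ middle letters. Then
\[
\Bigl|\log\frac{\phi(\sA\sB\sC)\,\phi(\sB)}{\phi(\sA\sB)\,\phi(\sB\sC)}\Bigr|\le C\theta^k .
\]
\end{lem}

\begin{proof}
Let $\cY'=\{|z_\vv|\le10L+2\kappa|z_\hh|\}$. For every neck $y$, all frozen edges lie in $y+\cY'$. Let $\gamma_y$ be the boundary of the left half of a disc centred at $y$. Its radius is always taken large, and at least twice the distance from $y$ to any edge under consideration.

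\step1 \emph{Bounded $k$.}
Let $k=0$ and let $y$ be the junction. Forgetting the edges within a large fixed distance $h$ of $y$ changes all probabilities by bounded factors. The remaining edges are at distance at least $c(h+|p-y|)$ from $p\in\gamma_y$. By Lemma~\ref{ratio}, $\phi(\sA\sC)/(\phi(\sA)\phi(\sC))$ is bounded above and below. Applying this twice gives the lemma for bounded $k$.

\step2 \emph{A wall through a neck.}
Let $\nu$ be $\phi$ conditioned on the states of finitely many edges in $y+\cY'$. Assume that in the strip $|z_\hh-y_\hh|\le2L$ these are exactly the frozen edges of the contour, with their states. Let $h$ be a large integer. Put
\[
\gamma'=\{p\in\gamma_y:|p-y|\ge h/2\},\qquad r(p)=\frac{|p-y|}{20\kappa}.
\]
The discs $B(p,3r(p))$, $p\in\gamma'$, contain no conditioned edge. Let $W_0$ be the set of edges meeting the $L$-neighbourhood of the vertical segment $y+\{0\}\times[-h,h]$. Let $W$ be the union of $W_0$ and the wall of $\gamma'$. Let $\cW$ be the event that the unconditioned edges of $W_0$ are open and that $\gamma'$ is sealed.

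On $\cW$ the configuration in $W_0$ is $y+\omega^\natural$. So an open edge meeting $\gamma_y\setminus\gamma'$ is connected in $W_0$ to an open path which meets $\gamma'$ at height $\pm3h/4$ and has diameter at least $h/8$. By Lemma~\ref{sealed}, $\omega_W$ screens. By finite energy, and by \eqref{chain} with edges conditioned to be open, $\nu(\cW)\ge p_0>0$.

\step3 \emph{Influence across many necks.}
Let $y_1,\dots,y_m$ be consecutive necks in the interior of $\sB$, and let $e$ be an edge to the left of $y_1$. Let $\nu$ be $\phi$ conditioned on $\sB$ and on arbitrary states of the edges of $\sA$. Define
\[
\alpha(j)=\sup_X\bigl[\nu(e\text{ open}\mid X\text{ open})-\nu(e\text{ open}\mid X\text{ closed})\bigr].
\]
The supremum is over finite sets $X$ of unconditioned edges which lie to the right of $y_j$ and in $\bigcap_{i\le j}(y_i+\cY')$. Put $\alpha(j)=1$ for $j\le0$. We claim that $\alpha(j)\le C\theta^j$.

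Let $j>h$, and use the wall of Step 2 at $y=y_{j-h}$. Couple the two measures monotonically. Reveal $W_0$ first, and declare failure unless its unconditioned edges are open in both copies. Then reveal the rest of $W$ in order of increasing distance from $y$. Declare failure as soon as the copies disagree or $\gamma'$ is seen not to be sealed.

Condition on passing the first stage. By Proposition~\ref{mixing} and \eqref{chain}, failure at distance at least $s$ then has probability at most $Ce^{-c\max(s,h)}$. These constants do not depend on $h$, because both estimates allow edges conditioned to be open. Fix $h$ large. Let $\pi_s$ be the probability of failure with $s$ the smallest integer $\ge2h$ such that all revealed edges lie in $B(y,s)$. Then
\[
\sum_s\pi_s\le1-p_0',\qquad\pi_s\le Ce^{-cs},
\]
for some $p_0'>0$.

If there is no failure, the copies share a screening configuration on $W$. Since $X$ is outside $\gamma_y$, the conditional probabilities of $e$ are equal. After a failure, the two conditional measures lie between those obtained by closing and by opening both $X$ and the unconditioned edges of $B(y,s)$. For $i\le j-2s$ this disc lies to the right of $y_i$ and in $y_i+\cY'$, because $y\in y_i+\cY$ and necks are more than $M$ apart. The difference in the definition of $\alpha(j)$ is therefore at most $\sum_s\pi_s\alpha(j-2s)$. For $\theta$ close to $1$ we have $\sum_s\pi_s\theta^{-2s}\le1$, and the claim follows by induction. The same holds with left and right exchanged.

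\step4 \emph{Conclusion.}
Let $k$ be large, let $\nu=\phi(\cdot|\sB)$, and take the wall $W$ at the middle neck $y$ of $\sB$. Compare the measures obtained from $\nu$ by opening and by closing all edges of $\sA$ and $\sC$. For $e\in W$ within distance $k/10$ of $y$, the probabilities of being open differ by at most $C\theta^{k/4}$. This is Step 3, applied once to $\sC$ and once to $\sA$. For $e\in W$ at distance $s\ge k/10$ they differ by at most $Ce^{-cs}$, by Proposition~\ref{mixing}. Summing over $e$, we see that Lemma~\ref{bayes} applies with $p=p_0$ and $\delta\le Ce^{-ck}$.
\end{proof}

\subsection{Reduction to a random walk}

We use the decomposition of memory from \cite{CFF}, which was introduced in OZ theory by Ott and Velenik \cite{OV}. For a word \eqref{word} and $1\le i\le m+1$, let $q_i=\phi(w_i\mid w_0\cdots w_{i-1})$. For $0\le k<i$, let $q_i^{(k)}$ be the infimum of this conditional probability over all pasts which consist of an initial letter and middle letters and which end with $w_{i-k}\cdots w_{i-1}$. It depends only on $w_{i-k},\dots,w_i$ and is nondecreasing in $k$. Put $q_i^{(-1)}=0$ and $q_i^{(i)}=q_i$. By Lemma~\ref{decouple},
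\begin{equation}\label{memory}
q_i^{(k)}\ge q_i\exp(-2C\theta^k).
\end{equation}

Given the word, attach to the letters independent marks $k_i\in\{0,\dots,i\}$ with $\PP(k_i\le k)=q_i^{(k)}/q_i$. A marked word then has weight
\[
\phi(w_0)\prod_{i=1}^{m+1}\bigl(q_i^{(k_i)}-q_i^{(k_i-1)}\bigr).
\]
The neck before $w_j$ is a \emph{renewal} if $k_i\le i-j$ for all $i\ge j$. Cutting at the renewals gives an initial block, middle blocks and a final block. Blocks can be concatenated freely, and the weight is the product of their weights. Let $\mathsf a(y)$, $\mathsf p(y)$ and $\mathsf b(y)$ be the total weights of the blocks of the three kinds with displacement $y$. Let $g_0(x)$ be the weight of the marked contours without renewals. By \eqref{sumcontours},
\begin{equation}\label{renewal}
g=g_0+\sum_{n\ge0}\mathsf a*\mathsf p^{*n}*\mathsf b .
\end{equation}

\begin{lem}\label{tails}
Each of $g_0(y),\mathsf a(y),\mathsf p(y),\mathsf b(y)$ is at most $Ce^{-t\cdot y-c|y|}$. The functions $\mathsf a$ and $\mathsf b$ are not identically zero. The support of $\mathsf p$ lies in $\{y_\hh>M\}$ and generates the group $\Z^2$.
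\end{lem}

\begin{proof}
Fix a word, and test whether its second neck is a renewal. If the test first fails at the letter $w_i$, test next the neck following $w_i$. The marks to be examined then are fresh. By \eqref{memory}, each test succeeds with probability at least $c$, and the number of letters used by a failed test has exponential tails. So, with probability at least $1-Ce^{-cm}$, some neck other than the first and the last is a renewal.

By Theorem~\ref{gap} and \eqref{apriori}, the marked contours from $0$ to $y$ without such a renewal have total weight at most $Ce^{-t\cdot y-c|y|}$. This bounds $g_0$. Any block becomes such a contour after adding a fixed initial letter, a fixed final letter with mark $0$, or both. This bounds $\mathsf a$, $\mathsf p$ and $\mathsf b$.

Let $y$ be any site within distance $3$ of $(10M,0)$. Put $\omega^\natural$ in $\{|z_\hh|\le2M\}$ and $y+\omega^\natural$ in $\{|z_\hh-y_\hh|\le2M\}$. Outside these strips, close the edges in $[-4M,14M]\times[-L,L]$ and open all others. Take $u,v$ next to $(-3M,0)$ and $(13M,0)$. The resulting contour has necks at $0$ and $y$. A single middle letter with mark $0$ is a middle block of positive weight, so $y$ belongs to the group generated by the support of $\mathsf p$. These $y$ generate $\Z^2$. The same contour provides initial and final blocks.
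\end{proof}

\subsection{The geometry of $\partial\bK$}

Write $\hat f(s)=\sum_yf(y)e^{s\cdot y}$. By \eqref{apriori} and the definition of $\tau$, the sum $\hat g(s)$ is finite in the interior of $\bK$ and infinite outside $\bK$. By Lemma~\ref{tails}, the transforms of $g_0,\mathsf a,\mathsf p,\mathsf b$ are analytic near $t$, and the last three are positive. By \eqref{renewal}, for $s$ near $t$ the sum $\hat g(s)$ is finite exactly when $\hat{\mathsf p}(s)<1$. The horizontal derivative of $\hat{\mathsf p}$ is positive. Hence, near $t$,
\[
s\in\partial\bK\iff\hat{\mathsf p}(s)=1,
\]
and $\partial\bK$ is analytic there.

For such $s$, the weights $\mathsf p(y)e^{s\cdot y}$ are the law of a random step $Y$ with exponential tails. Its mean $\mathsf m=\nabla\hat{\mathsf p}(s)$ is an outer normal to $\bK$ at $s$. Let $Y_\perp$ be the component of $Y$ orthogonal to $\mathsf m$. The curvature of the level line $\{\hat{\mathsf p}=1\}$ is
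\begin{equation}\label{curv}
\chi=\mathbb E\,Y_\perp^2\big/|\mathsf m| .
\end{equation}
It is positive, because the support of $\mathsf p$ spans $\R^2$. Since $t$ was arbitrary, Theorem~\ref{B} follows. The radius of curvature of a convex body with support function $\tau$ is $\tau+\tau''$, so $\chi$ is the inverse stiffness. \qed

\subsection{Proof of the OZ formula}

Finitely many of the above neighbourhoods cover $\partial\bK$. Given $x$, let $s\in\partial\bK$ be the point with outer normal $x/|x|$. It depends analytically on $x/|x|$, and $s\cdot x=\tau(x)$.

Let $G$ be the Green function of the walk with steps $Y$. Make the walk lazy, which multiplies $G$ by $2$. By Lemma~\ref{tails}, the lazy walk is aperiodic on $\Z^2$ and has a nondegenerate covariance. The local limit theorem \cite[\S22]{BR} says that its $n$-step probabilities differ from the Gaussian density by $O\bigl(n^{-3/2}(1+\rho/\sqrt n)^{-4}\bigr)$, where $\rho$ is the distance from the mean. Summing over $n$ and using \eqref{curv}, we get
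\begin{equation}\label{green}
G(z)=\frac1{|\mathsf m|\sqrt{2\pi\chi z_\parallel}}\Bigl(\exp\Bigl(-\frac{z_\perp^2}{2\chi z_\parallel}\Bigr)+o(1)\Bigr),\qquad z_\parallel\to\infty,
\end{equation}
uniformly in $z_\perp$ and $s$. By \eqref{renewal},
\[
e^{\tau(x)}g(x)=O(e^{-c|x|})+\sum_{y,y'}\mathsf a(y)\,\mathsf b(y')\,e^{s\cdot(y+y')}\,G(x-y-y').
\]
The terms with $|y|+|y'|>|x|^{1/4}$ are negligible by Lemma~\ref{tails}. This gives Theorem~\ref{A} with
\[
\Psi=\frac{\hat{\mathsf a}(s)\,\hat{\mathsf b}(s)}{|\mathsf m|\sqrt{2\pi\chi}} .
\]
\qed

\subsection{Proof of the invariance principle}

The Edwards--Sokal coupling passes to the limit, as in \eqref{gFK}, and gives the following description of $\mu^x$. Sample $\omega$ from $\phi(\cdot|D(0,x))$, and let $F_x\sd\partial S$ be the cut of Lemma~\ref{local}. Let $\sigma'$ be $+1$ on the infinite cluster, with independent fair signs on the finite clusters. Then $\sigma=\sigma'\,\eta\,(-1)^{\mathbf 1_S}$.

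Up to an event of exponentially small probability, the marked contour is a sequence of independent tilted blocks conditioned to have total displacement $x$. By \eqref{green}, the conditioning costs only a power of $|x|$, and the displacements of the two end blocks are tight. Let $h_x(r)$ be the transversal coordinate of the first renewal whose parallel coordinate is at least $r$, and $0$ if there is none.

Fix the end blocks and $\delta>0$. Stop the walk when it first passes the level $(1-\delta)|x|$. With respect to the unconditioned walk, the stopped walk has density $G(z)/G(z')$. Here $z'$ is the total displacement and $z$ is the displacement that remains. By \eqref{green}, this density is bounded outside a negligible event, and it converges to the density of the Brownian bridge with respect to Brownian motion on $[0,1-\delta]$. Donsker's theorem gives convergence on $[0,1-\delta]$, with variance \eqref{curv} per unit length. The same argument for the reversed walk gives tightness near $1$. This proves (2).

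The diameter of a tilted block has exponential tails. Indeed, the blocks of diameter at least $d$ with a given displacement $y$ have weight at most $Ce^{-cd}$ by \eqref{size}, and Lemma~\ref{tails} takes care of $|y|\ge c'd$. So the following hold with probability tending to one. All blocks have diameter at most $\log^2|x|$. Any $k\ge\log^2|x|$ consecutive steps have total length at most $Ck$, and advance by at least $ck$ in the direction of $x$.

On this event, a point at transversal distance $\rho\ge\log^3|x|$ from the graph of $h_x$ is at distance at least $c\rho$ from the contour. Let $a$ be a vertex as in (1), and follow the transversal half-line from $a$ away from the graph. We find that $\eta(-1)^{\mathbf 1_S}$ equals $+1$ at $a$ if $a$ is above the graph, and $-1$ if it is below.

Condition on such a contour. By Proposition~\ref{mixing} we can couple $\omega$ with a sample $\omega^+$ of $\phi$ so that, with probability tending to one, they agree within distance $2\log^2|x|$ of all vertices $a$ in (1). By \eqref{chain}, with probability tending to one, all the half-lines above are sealed in both configurations for $r(p)=\log^2|x|+c'|p-a|$, with $c'$ small. Lemma~\ref{sealed}, applied to longer and longer pieces, then shows that $a$ is in the infinite cluster if and only if it is $\log^2|x|$-long. Give the same signs to the common finite clusters of $\omega$ and $\omega^+$. This proves (1), and hence Theorem~\ref{C}. \qed

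\section{Local uniqueness below $T_c$}\label{secunique}

We prove Proposition~\ref{unique}. In dimensions $d\ge3$, such estimates are due to Pisztora \cite{Pi} and Bodineau \cite{Bo}. We follow the plan of Severo \cite{Se}: transfer the surface tension bound to free boundary conditions, and then merge clusters by sprinkling, as in \cite{BT}. Each of the two steps is carried out differently here. The second uses the crossings of edges in the plane.

Fix $\beta_c<\beta_1<\beta_2<\beta$ such that the free and wired infinite volume measures coincide at $\beta_2$. This excludes only countably many values \cite[Chapter 4]{Gr}. The conditional probability that an edge is open is $p_e$ or $p_e/(2-p_e)$, and both increase strictly with $\beta$. Revealing edges one at a time, we find $\varepsilon>0$ such that, in every domain and with every boundary condition,
\begin{equation}\label{sprinkle}
\phi_{\beta_1}\preceq\text{law of }\omega\setminus\zeta,\qquad
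\text{law of }\omega\cup\zeta\preceq\phi_\beta .
\end{equation}
Here $\omega$ has law $\phi_{\beta_2}$, and $\zeta$ is an independent Bernoulli percolation with parameter $\varepsilon$.

\subsection{Changing the boundary conditions}

\begin{lem}\label{transfer}
At $\beta_2$, the following hold under $\phi^\xi_{B_{7n}}$ as $n\to\infty$, uniformly in $\xi$.

\textup{(a)} For every $\delta>0$, the number of clusters of the configuration in $B_{5n}$ that meet $B_{4n}$ and have diameter at least $\delta n$ is $o(n)$ in probability.

\textup{(b)} If $A_n$ are decreasing events in $B_{5n}$ with $\phi_{\beta_2}(A_n)\le e^{-cn}$, then their probability tends to $0$.
\end{lem}

\begin{proof}
Let $\Sigma\subset B_{6n}$ be a union of boundedly many segments and circles. Consider the configuration restricted to the $m$-neighbourhood of $\Sigma$. Let $\mathcal N$ be the number of its clusters that meet $\Sigma$ and have diameter at least $m/2$.

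Cover the $R$-neighbourhood of $\Sigma$ by $Cn/k$ discs $B(z,k)$ centred at sites. If two of these clusters meet the same disc, then two distinct clusters of $B(z,m/5)$ join it to the boundary. Let $\pi(k,m)$ be the infinite volume probability of this event. By uniqueness of the infinite cluster \cite[Chapter 5]{Gr}, $\pi(k,m)\to0$ as $m\to\infty$. At $\beta_2$, local probabilities converge uniformly in $\xi$. Hence
\[
\limsup_{n\to\infty}\frac{\mathbb E\,\mathcal N}n\le\frac Ck+Ck\,\pi(k,m),
\]
which can be made arbitrarily small. Taking for $\Sigma$ a grid of mesh $\delta n/4$ in $B_{4.5n}$ gives (a).

For (b), it suffices to treat the free boundary condition. Couple the free and wired measures so that $\omega^0\le\omega^1$. Let $\xi^0,\xi^1$ be the partitions which they induce on the boundary of $B_{5n}$ from outside. Let $\Delta$ be the difference of their numbers of classes. Since $\xi^0$ refines $\xi^1$, we have $\phi^{\xi^0}_{B_{5n}}\le2^\Delta\phi^{\xi^1}_{B_{5n}}$ on all events.

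Take for $\Sigma$ the circle of radius $5n+m+R$. Let the band consist of the edges of $B_{5n+2m+R}$ which are not in $B_{5n}$. The partition induced by $\omega^0$ on the band alone is finer than $\xi^0$. Wiring everything beyond the band removes at most $\mathcal N(\omega^0)$ classes. Opening the edges of the band where $\omega^0\ne\omega^1$ then removes at most one class per edge, and leaves a partition coarser than $\xi^1$. For fixed $m$ the expected number of these edges is $o(n)$. So $\mathbb E\Delta=o(n)$, and
\[
\phi^0_{B_{7n}}(A_n)\le\PP(\Delta>cn)+2^{cn}\phi^1_{B_{7n}}(A_n)\le o(1)+2^{cn}e^{-cn}.\qedhere
\]
\end{proof}

\subsection{Merging clusters}

\begin{lem}\label{curve}
Let $\gamma$ be a polygonal line between sites $u$ and $v$. Suppose that every open edge meeting $\gamma$ belongs to a cluster of diameter at most $r$. Then, after closing at most $C(r+1)$ edges near $u$ and $v$, there is a closed cut between them within distance $r+2R$ of $\gamma$.
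\end{lem}

\begin{proof}
Perturb $\gamma$ to make it generic, and let $F$ be the cut it defines. Close the edges meeting two fixed segments of length $r+1$ starting at $u$ and $v$. In the clusters meeting $\gamma$, no open cycle now winds around $u$ or $v$, so every open cycle meets $F$ evenly. Hence there is a set $S$ of vertices of these clusters such that $F$ and $\partial S$ contain the same open edges. Take $F\sd\partial S$.
\end{proof}

Let $U_n$ be the event that $\omega$ connects $B_{n/4}$ to the complement of $B_{3n}$, and that all clusters of $\omega$ in $B_{5n}$ which cross $B_{2n}\setminus B_n$ are connected by $\omega\cup\zeta$ in $B_{5n}$.

\begin{lem}\label{merge}
If $\omega$ has law $\phi^\xi_{B_{7n},\beta_2}$, then $\PP(U_n)\to1$, uniformly in $\xi$.
\end{lem}

\begin{proof}
\step1 Let $A'_n$ be the event that $B_{n/4}$ is not connected to the complement of $B_{3n}$. Suppose its translates by $j\lfloor n/8\rfloor e_1$, $0\le j\le k$, all occur. Then Lemma~\ref{curve} applies, with $r=6n$, to the segment joining these sites. By FKG and finite energy, at $\beta_2$,
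\[
c^n\phi(A'_n)^{k+1}\le g(k\lfloor n/8\rfloor e_1).
\]
Let $k\to\infty$. By Lemma~\ref{tension}, $\phi(A'_n)\le e^{-cn}$.

Let $A_n$ be the event that there is a cut in $B_{5n}$ with at most $\delta n$ open edges, between two sites of $B_{3n}$ at distance at least $n/2$. Removing $\zeta$ closes such a cut with probability at least $\varepsilon^{\delta n}$. By \eqref{sprinkle} and Lemma~\ref{tension} at $\beta_1$,
\[
\phi_{\beta_2}(A_n)\le Cn^4\varepsilon^{-\delta n}e^{-cn}.
\]
Fix $\delta$ small. By Lemma~\ref{transfer}(b), we may assume that neither $A_n$ nor $A'_n$ occurs.

\step2 Call a cluster of $\omega$ in $B_{5n}$ \emph{large} if it meets $B_{4n}$ and has diameter at least $\delta'n$, where $\delta'$ is much smaller than $\delta$. Split the large clusters into two families, each containing a cluster which crosses $B_{2n}\setminus B_n$. A \emph{contact} is a point of $B_{2n}$ lying on an edge of each family. We claim that at least $\delta n/2$ edges of large clusters contain a contact.

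Remove these edges. What remains of the two families is disjoint in $B_{2n}$. If it separated the two boundary circles of the annulus, so would one of its connected components. That component would belong to one family and meet the crossing cluster of the other. The meeting point would be a contact on a remaining edge, which is impossible.

So a polygonal line crosses the annulus and avoids all remaining edges of large clusters. Extend its ends to sites, removing boundedly many further edges. If fewer than $\delta n/2$ edges had contained a contact, Lemma~\ref{curve} with $r=\delta'n$ would give $A_n$. This proves the claim.

\step3 There are thus $cn$ contacts at mutual distances more than $10R$. By (G1), $\zeta$ joins the two families near each of them with probability at least $c$, independently. By Lemma~\ref{transfer}(a), the number of splittings is $2^{o(n)}$ with probability tending to one. So, with probability tending to one, $\zeta$ joins the two families of every splitting. If two crossing clusters were not connected by $\omega\cup\zeta$, we could split the large clusters according to whether they are connected to the first, and get a contradiction.
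\end{proof}

\subsection{Proof of Proposition~\ref{unique}}

Fix $n$ large, and consider the translates of $U_n$ by the points of $\lfloor n/2\rfloor\Z^2$. If they occur at two neighbouring points, the corresponding crossing clusters are connected in $\omega\cup\zeta$. By Lemma~\ref{merge} and \cite{LSS}, at distance $7n$ from the boundary of any domain these events dominate an independent site percolation of density close to one.

The Peierls argument for this percolation, finite energy and \eqref{sprinkle} give the following at $\beta$. Each statement holds with free boundary conditions on the indicated domain.
\begin{itemize}
\item[(i)] In $B(z,2r)$, the disc $B(z,k)$ is connected to the complement of $B(z,r)$ with probability at least $1-Ce^{-ck}$, for all $r\ge k$.
\item[(ii)] In $B(a,2k)$, the vertex $a$ is $k$-long with probability at least $c$.
\item[(iii)] Let $Q=\{z:s<|z|_\infty\le s+w\}$, with $w$ large and $w\le s\le w^3$. In $\E_Q$, any two vertices are connected with probability at least $c$.
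\end{itemize}
These events are increasing. So the bounds hold for all boundary conditions and all $J'\ge J$. Item (ii) is the second claim of the proposition.

Let $a,b\in B_\rho$. Take $c\sqrt\rho$ nested frames $Q_j$ as in (iii), of width $\sqrt\rho$ and spaced by $2\sqrt\rho$, with inner radii $s_j\in[1.1\rho,1.2\rho]$. Before step $j$, reveal all edges outside $\E_{\{|z|_\infty>s_j\}}$. If $a$ and $b$ are both connected to the complement of $B_{2\rho}$, the revealed edges connect each of them to a vertex of $\E_{Q_j}$. By (iii), these two vertices are connected in $\E_{Q_j}$ with conditional probability at least $c$. Sum over $a$ and $b$. With probability at least $1-C\rho^4e^{-c\sqrt\rho}$, all vertices of $B_\rho$ which are connected to the complement of $B_{2\rho}$ are connected to each other in $B_{2\rho}$.

Require this event, with $\rho=k/10$, around every site of $B(z,r+2)$. Require also that the disc of radius $k/20$ around each of these sites is connected to distance $2k$. Together these events imply $\cG(z,r,k)$, and a union bound concludes. \qed

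\section{Exponential mixing}\label{secmixing}

We prove Proposition~\ref{mixing}. For $d\ge3$ the corresponding result is due to Duminil-Copin, Goswami and Raoufi \cite{DGR}, and we start from their random current formula; see also \cite{GPPS}. The idea of controlling the double current through local majority signs of a product of two Ising configurations is taken from Ge, Li, Mei and Xia \cite{GLMX}. We combine it with a cluster flipping argument, which makes it unnecessary to single out a cluster attached to the boundary.

\subsection{Random currents}

Let $G$ be the graph in $B(a,n)$, with couplings $J'\ge J$. Let $G^+$ be $G$ with one extra vertex joined to all boundary vertices. Our bounds will be uniform in the coupling of the extra edges, which we finally send to infinity. Since $e$ is open with probability $p_e(1+\langle\sigma_e\rangle)/2$, it suffices to bound $\langle\sigma_e\rangle_{G^+}-\langle\sigma_e\rangle_G$.

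A current $\mathbf n$ has weight $\prod_f(\beta J'_f)^{\mathbf n_f}/\mathbf n_f!$, and its sources are its vertices of odd degree. Let $\mathbf n_1$ be a random current on $G^+$ with sources $a,b$. Let $\mathbf n_2$ be an independent sourceless current on $G$. In this section a \emph{current cluster} is a component of the graph formed by the edges of $G$ on which $\mathbf n_1+\mathbf n_2>0$. For a set $S$ of vertices of $G$, the switching lemma \cite{ADS,ADTW} gives
\[
\PP(\text{every current cluster meets $S$ evenly})
=\frac{\langle\sigma_e\sigma_S\rangle_{G^+}\langle\sigma_S\rangle_G}{\langle\sigma_e\rangle_{G^+}} .
\]
Taking $S=\{a,b\}$, we get
\begin{equation}\label{twoarm}
\langle\sigma_e\rangle_{G^+}-\langle\sigma_e\rangle_G\le\PP(a,b\text{ are in different current clusters}).
\end{equation}
Give independent fair signs to the current clusters, and call the resulting spin configuration $\vartheta$. The switching formula computes all its moments. Let $\sigma,\sigma'$ be independent Ising configurations on $G^+$ and $G$. Since $\langle\sigma_e\rangle_{G^+}\ge\tanh\beta J_e$, every event $A$ satisfies
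\begin{equation}\label{xor}
\PP(\vartheta\in A)=\frac{\mathbb E[\sigma_e\,;\,\sigma\sigma'\in A]}{\langle\sigma_e\rangle_{G^+}}\le C\,\PP(\sigma\sigma'\in A).
\end{equation}

\subsection{Defects are sparse}

Tile the plane by squares of side $q=k^4$, where $k$ is large. Two squares are neighbours if they touch. Put $m=\lfloor n/20q\rfloor$, and consider the squares within $7m$ steps of the one containing $a$.

The \emph{label} of a square is the sign of the sum of the spins in it. A square is a \emph{defect} if its label is $0$ or differs from that of a neighbour. A spin configuration is \emph{regular} if, in every connected set of at least $m$ squares, less than a quarter are defects.

\begin{lem}\label{regular}
For $k$ large, $\vartheta$ is regular with probability at least $1-Ce^{-cn}$.
\end{lem}

\begin{proof}
By \eqref{xor} it is enough to treat $\sigma\sigma'$. Construct $\sigma$ and $\sigma'$ from random-cluster configurations $\omega,\omega'$ and independent fair signs at the vertices. Each cluster takes the sign of its first vertex in a fixed order.

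Let $z$ be a site at the centre of a square, and suppose that $\cG(z,3q,k)$ holds for $\omega$ and $\omega'$. Then the $k$-long vertices of $B(z,3q)$ have a common spin $\varsigma$ in $\sigma$, and a common spin $\varsigma'$ in $\sigma'$. In this square and in each of its neighbours,
\[
\sum\sigma\sigma'=\varsigma\varsigma'X_0+\varsigma'X_1+\varsigma X_2+X_3 .
\]
Here $X_0$ counts the vertices which are $k$-long in both configurations. The term $X_1$ is the sum of $\sigma$ over the vertices which are $k$-long only in $\omega'$, and $X_2$ is defined symmetrically. The term $X_3$ is the sum of $\sigma\sigma'$ over the remaining vertices.

The $X_i$ are local functions of the edges and signs. For $i\ge1$ we have $\mathbb EX_i^2\le Ck^2q^2=Ck^{10}$. By the second bound in Proposition~\ref{unique}, applied to vertices spaced by $5k$, $X_0$ dominates a binomial variable with mean $cq^2/k^2=ck^6$.

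So consider the local event that $\cG(z,3q,k)$ holds in both configurations and that $X_0>|X_1|+|X_2|+|X_3|$ in all nine squares. Its probability tends to one as $k\to\infty$, whatever the edges and signs outside $B(z,4q)$. On this event the square is not a defect. The Peierls argument concludes.
\end{proof}

\subsection{Proof of Proposition~\ref{mixing}}

A \emph{crossing} is a path of neighbouring squares which starts at a square containing $a$ or $b$ and stops on reaching distance $5m$ steps from the square of $a$.

\step1 \emph{Free squares.}
Let $\mathcal D$ be the union of the defect sets of two regular configurations. In every connected set of at least $m$ squares, more than half lie outside $\mathcal D$. In particular, the components of $\mathcal D$ have fewer than $m$ squares. Call a square within $5m$ steps \emph{free} if it neither belongs to a component of $\mathcal D$ nor is surrounded by one.

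Any two free squares are joined by a path avoiding $\mathcal D$, obtained by going around its components. So in each of the two configurations all free squares have the same label. Taking the two configurations equal, we define in this way the \emph{phase} of a regular configuration. A square which is free for a pair is free for each member of the pair.

Every crossing contains at least $m/2$ free squares. Indeed, take its free squares together with the outermost components of $\mathcal D$ that contain or surround its other squares. They form a connected set of at least $m$ squares.

\step2 \emph{One current cluster meets all crossings many times.}
Flip the signs of the current clusters one after another. This gives configurations $\vartheta=\vartheta^0,\vartheta^1,\dots$ which reach $-\vartheta$ after at most $Cn^2$ steps. Each has the law of $\vartheta$. By Lemma~\ref{regular}, all of them are regular outside an event of probability $Ce^{-cn}$.

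The phases of $\vartheta$ and $-\vartheta$ are opposite. So the phase changes at some step. The cluster flipped at that step changes the label of every square which is free for the two configurations involved. Hence it visits at least $m/2$ squares of every crossing.

\step3 \emph{Conclusion.}
Condition on the parities of $\mathbf n_1$ and $\mathbf n_2$ on all edges. Edges of $G$ on which both are even then carry a positive current independently, each with probability at least $c$.

On the event in \eqref{twoarm}, the odd edges of $\mathbf n_1$ join $a$ to $b$ only through the extra vertex. So they contain paths $\pi_a,\pi_b$ in $G$ from $a$ and $b$ to the boundary. We choose these paths as functions of the parities. The squares visited by each of them contain a crossing.

Divide the squares into four classes so that no two squares in a class are neighbours. Fix a class and a vertex $w$. For each square of the class visited by $\pi_a$, let $Q$ be the set of sites within distance $R$ of it. The graphs $\E_Q$ are disjoint and connected.

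Explore the current cluster of $w$. When the exploration first reaches a vertex of one of the $\E_Q$, reveal all edges of that graph. With conditional probability at least $c$ they all carry a positive current, and then $w$ is connected to $a$. So the probability that the cluster of $w$ visits $m/8$ of these squares without containing $a$ is at most $(1-c)^{m/8}$. Sum over $w$ and over the four classes, and do the same for $b$.

Outside an event of probability $Ce^{-cn}$, the cluster found in Step 2 would therefore contain both $a$ and $b$. So the right side of \eqref{twoarm} is at most $Ce^{-cn}$. \qed

\end{document}
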